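\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\W}{\mathrm{W}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

\title[Blow-up with almost constant density]
{Blow-up without vacuum or concentration for the compressible Navier--Stokes system in critical spaces}
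\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the barotropic compressible Navier--Stokes system in a ball of $\IR^d$ ($d\geq2$) when the shear viscosity increases with the density. We construct solutions with \emph{critical regularity} that blow up in finite time, although the density stays arbitrarily close to a positive constant and the velocity stays arbitrarily small. The result covers the viscous shallow water equations.

The proof superposes infinitely many small density layers. Each of them is amplified by the strain that the previous ones have produced, and increases that strain in turn.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the lifespan of solutions to the \emph{barotropic compressible Navier--Stokes system} in a smooth bounded domain $\Omega$ of $\IR^d$, $d\geq2$:
\begin{equation}\label{eq:CNS}
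\left\{\begin{aligned}
&\partial_t\rho+\divergence(\rho u)=0&&\text{in }(0,T)\times\Omega,\\
&\partial_t(\rho u)+\divergence(\rho u\otimes u)-2\divergence(\mu D(u))-\nabla(\lambda\divergence u)+\nabla P=0&&\text{in }(0,T)\times\Omega,\\
&u=0&&\text{on }(0,T)\times\partial\Omega,\\
&(\rho,u)|_{t=0}=(\rho_0,u_0)&&\text{in }\Omega.
\end{aligned}\right.
\end{equation}
Here $\rho>0$ is the density, $u$ is the velocity, $Du$ is its Jacobian matrix and $D(u):=\frac12(Du+{}^T\!Du)$. The pressure $P$ and the viscosities $\mu,\lambda$ are smooth functions of $\rho$, with $\mu>0$ and $\nu:=\lambda+2\mu>0$.

\medbreak
The local theory of \eqref{eq:CNS} goes back to J.~Serrin \cite{Serrin}, J.~Nash \cite{Nash} and V.~Solonnikov \cite{Sol}, and the global theory near a stable equilibrium to A.~Matsumura and T.~Nishida \cite{MN}. Both have since been brought down to the level of regularity dictated by scaling, namely
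\begin{equation}\label{eq:critical}
(\rho_0-1,u_0)\in\B^{d/p}_{p,1}\times\B^{d/p-1}_{p,1}.
\end{equation}
For the whole space, see R.~Danchin \cite{D00,D14} and the recent work \cite{GSY}. For bounded domains and $d-1<p<2d$, R.~Danchin and P.~Tolksdorf \cite{DT} proved that all data \eqref{eq:critical} with $\inf\rho_0>0$ generate a unique local solution, with $u\in\L^1(0,T;\B^{d/p+1}_{p,1})$ and thus $\nabla u\in\L^1(0,T;\L^\infty)$. They also proved that the solution is global if $P'(1)>0$, $\rho_0$ has average $1$ and the norm \eqref{eq:critical} is small. A local theory in more general domains is given in \cite{KS}.

Less is known about how such solutions may cease to exist. Imploding solutions in dimension three were constructed by F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS}. See also \cite{BCG,CGSS}, and \cite{CLZ} for density-dependent viscosities. Formation of vacuum at the boundary in spherically symmetric flows is shown in \cite{HL}. In these examples the density tends to $\infty$ or to $0$. For constant viscosities this is no accident. When $d=3$ and $\lambda<7\mu$, a strong solution persists as long as its density is bounded \cite{SWZ}. Moreover, in the whole space, data of small energy with bounded density give global solutions \cite{Hoff,HLX}. The large two-dimensional solutions of \cite{VK} also require $\mu$ to be constant.

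\medbreak
For the general viscosities allowed in \cite{D14,DT}, two questions thus arise:
\begin{itemize}
\item can a solution with critical regularity break down while the density stays away from $0$ and $\infty$?
\item is it enough, for global existence, that the data be small in $\L^\infty$ and in a critical space with last index larger than $1$?
\end{itemize}
We shall see that the answers are yes and no, respectively, as soon as the shear viscosity increases with the density. More precisely, we assume that
\begin{equation}\label{eq:hyp}
\chi_0:=\frac{\mu'(1)}{\nu(1)}>0\quad\text{and}\quad\lambda(1)+\mu(1)\neq0.
\end{equation}
If $d\geq3$, the second condition follows from the physical constraint $2\mu+d\lambda\geq0$. Nothing is assumed on $P$.

The mechanism is as follows. Consider a small density wave of wave vector $k$ carried by a straining flow. Its light parts are less viscous than its heavy parts, so they dilate faster when the wave is stretched. As a result, its amplitude varies like $|k|^{-2\chi_0}$. Conversely, an inhomogeneity of the viscosity modifies the strain at its center, and a well-chosen one increases it. We nest infinitely many such \emph{layers} at smaller and smaller scales. All of them have a comparable effect near the final time. However, the deeper ones have undergone more stretching, so that their \emph{initial} amplitudes are summable.

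The main obstacle is that a layer also changes the density at its center, and these changes add up. We therefore use wave packets with a large number $J$ of vanishing moments. They affect the density $J^2$ times less than the strain. A second difficulty is that the analysis of one layer has to be uniform with respect to all the previous ones. It is overcome by reduction to a problem in $\IR^d$ that only sees the density and the velocity gradient at the origin.

Several ingredients have a history. The instability of a compacting medium whose viscosity depends on its porosity was pointed out by D.~Stevenson \cite{Stev}. Plane waves on linear flows are a classical tool \cite{CC}, and so is the use of nested laminates to produce large gradients in elliptic problems \cite{AFS}. For the incompressible Euler equations, the accumulation of strain over many scales is central in \cite{BL,Elgindi}, and a blow-up built layer by layer is obtained in \cite{CMZ}.

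\medbreak
We now state our results. We assume throughout that $\Omega$ contains the origin and is invariant under the group $O(1)\times O(d-1)$. A ball is the simplest example.

\begin{theorem}\label{Thm:main}
Assume \eqref{eq:hyp}, and let
$$\max\Bigl(d,\frac d{2\chi_0}\Bigr)<p<\infty,\qquad 1<m\leq\infty,\qquad 1\leq r<\infty,\qquad\eps>0.$$
There exist $T\in(0,\eps]$ and a solution
$$(\rho,u)\in\cC\bigl([0,T);\B^{d/p}_{p,1}(\Omega)\times\B^{d/p+1}_{p,1}(\Omega;\IR^d)\bigr)$$
of System \eqref{eq:CNS}, with $\rho>0$, that has the following properties.
\begin{enumerate}
\item The initial density has average $1$, is smooth away from the origin, and
$$\|\rho_0-1\|_{\B^{d/p}_{p,m}}+\|\rho_0-1\|_{\H^{d/2}}\leq\eps.$$
\item For all $t\in[0,T)$, it holds $\|\rho(t)-1\|_{\L^\infty}+\|u(t)\|_{\W^{1,r}}\leq\eps$.
\item The solution blows up at time $T$:
$$\int_0^T|Du(t,0)|\,\d t=\infty.$$
\end{enumerate}
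For each $T'<T$, it is the only solution with these data such that $\rho$ is continuous and positive on $[0,T']\times\overline\Omega$ and $u\in\cC([0,T'];\cC^1(\overline\Omega))$.
\end{theorem}

To our knowledge, this is the first blow-up result for \eqref{eq:CNS} in which the density remains bounded and bounded away from zero. If $\chi_0>1/4$, then one can take $p<2d$, and the solution is the one provided by the critical theory.

\begin{corollary}\label{c:critical}
Assume \eqref{eq:hyp} and $\max(d,d/(2\chi_0))<p<2d$. For all $m>1$ and $\eps>0$, there are data \eqref{eq:critical}, with $\rho_0$ of average $1$ and
$$\|\rho_0-1\|_{\L^\infty}+\|\rho_0-1\|_{\B^{d/p}_{p,m}}+\|u_0\|_{\B^{d/p-1}_{p,1}}\leq\eps,$$
for which the solution of \cite[Thm.~1.1]{DT} has a finite lifespan and satisfies $|\rho-1|+|u|\leq\eps$ on the whole of it.
\end{corollary}

In particular, the last index $1$ in the smallness condition on the density in \cite[Thm.~1.3]{DT} cannot be increased. For the \emph{viscous shallow water equations} ($d=2$, $\mu=\rho$, $\lambda=0$) we have $\chi_0=1/2$, so the corollary holds for all $p\in(2,4)$. More generally, $\chi_0=1/2$ whenever $\mu'(1)>0$ and the Bresch--Desjardins relation $\lambda=2(\rho\mu'-\mu)$ holds. Note that the entropy of \cite{BD} is arbitrarily small for our data.

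The construction also rules out Lipschitz bounds for smooth solutions in terms of critical norms.

\begin{theorem}\label{Thm:smooth}
Under the assumptions of Theorem~\ref{Thm:main}, there is a sequence $(\rho^n,u^n)$ of solutions of \eqref{eq:CNS} in $\cC^\infty([0,T]\times\overline\Omega)$ that satisfy (1) and (2), whose data converge in $\B^{d/p}_{p,1}\times\B^{d/p+1}_{p,1}$, and such that $\int_0^T|Du^n(t,0)|\,\d t\to\infty$.
\end{theorem}

\begin{remark}
The initial density of Theorem~\ref{Thm:main} is continuous and the initial velocity is $\cC^1$, but we obtain no H\"older regularity of $\rho_0$ at the origin. We do not decide whether a single smooth solution can blow up in this way.
\end{remark}

The paper is organized as follows. Section~\ref{s:background} fixes the notation and recalls some classical facts. The next two sections concern one layer in a linear flow: we solve the corresponding problem in $\IR^d$, then design the layer from its linearization. In Section~\ref{s:insertion}, we insert a layer into a smooth solution of \eqref{eq:CNS}. The iteration is performed in Section~\ref{s:blowup}. Smoothness and uniqueness are discussed in the Appendix.

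\section{Some background on smooth solutions}\label{s:background}

From now on $p$ is as in Theorem~\ref{Thm:main}. Increasing $r$ if needed, we assume that $r>p$ and $2/r<1-d/p$, so that $r>d+2$. The letter $C_0$ stands for constants that depend only on $\Omega,d,p,r$ and the functions $\mu,\lambda,P$. All times $T$ are at most $1$.

We work with $\theta:=\log\rho$ and regard $\mu,\lambda,\nu,P$ as functions of $\theta$. Their derivatives with respect to $\theta$ are denoted by $\mu_1,\lambda_1,P_1$. We put $\chi:=\mu_1/\nu$, so that $\chi(0)=\chi_0$. The stress tensor is $\IS(\theta,Du)$, with
$$\IS(\theta,G):=\mu(\theta)(G+{}^TG)+\bigl(\lambda(\theta)\tr G-P(\theta)\bigr)\Id.$$
System \eqref{eq:CNS} then reads
\begin{equation}\label{eq:theta}
\partial_t\theta+u\cdot\nabla\theta+\divergence u=0,\qquad
\partial_tu+u\cdot\nabla u+L_\theta u=B(\theta,Du)\nabla\theta,
\end{equation}
where $L_\theta:=-\e^{-\theta}\bigl(\mu\Delta+(\lambda+\mu)\nabla\divergence\bigr)$ and $B:=\e^{-\theta}\partial_\theta\IS$. Note that $B$ is affine in $Du$.

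The Lam\'e operator $L_0$ has maximal regularity (see \cite{D10,DHP}). If $v$ vanishes on $\partial\Omega$ and at $t=0$, then for $\beta\in\{3/2,r\}$,
\begin{equation}\label{eq:maxreg}
\|\partial_tv\|_{\L^r(0,T;\L^\beta)}+\|v\|_{\L^r(0,T;\W^{2,\beta})}\leq C_0\|\partial_tv+L_0v\|_{\L^r(0,T;\L^\beta)}.
\end{equation}
Let $\W^{2,1}_r(T):=\W^{1,r}(0,T;\L^r)\cap\L^r(0,T;\W^{2,r})$. By the choice of $r$ and the trace theorem,
\begin{equation}\label{eq:embed}
\W^{1,r}\hookrightarrow\B^{d/p}_{p,1}\hookrightarrow\cC(\overline\Omega)\quad\text{and}\quad
\W^{2,1}_r(T)\hookrightarrow\cC([0,T];\B^{d/p+1}_{p,1}\cap\W^{1,r}).
\end{equation}
The last embedding is uniform in $T$ for functions that vanish at $t=0$.

In what follows, $\eps_0>0$ is a small constant with the same dependence as $C_0$. We shall need the following classical result, whose proof is recalled in the Appendix.

\begin{proposition}\label{p:classical}
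For $(\theta_0,u_0)\in\cC^\infty_c(\Omega)$, System \eqref{eq:theta} with $u|_{\partial\Omega}=0$ has a unique maximal solution, which belongs to $\cC([0,T];\W^{1,r})\times\W^{2,1}_r(T)$ for all $T<T^*$. If $T^*<\infty$, then this norm is unbounded as $T\to T^*$. If $|\theta|\leq3\eps_0$ on $[0,T]\times\Omega$, then the solution is $\cC^\infty$ on $[0,T]\times\overline\Omega$.
\end{proposition}

A function $f$ or a vector field $u$ is called \emph{symmetric} if $f(Qx)=f(x)$, respectively $u(Qx)=Qu(x)$, for all $Q\in O(1)\times O(d-1)$. Symmetric fields are odd. By uniqueness, symmetric data give symmetric solutions. To such a solution we attach its \emph{central curve}
$$q(t):=\theta(t,0),\qquad M(t):=Du(t,0)=\diag\bigl(M_1(t),M_2(t),\dots,M_2(t)\bigr).$$
Since $u(t,0)=0$, it satisfies $\dot q=-\tr M$. By a \emph{curve}, we mean any smooth pair $(q,M)$ on $[0,T]$ of this form with $\dot q=-\tr M$. Its \emph{strain} is $S:=2(M_1-M_2)$, and we have
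\begin{equation}\label{eq:M1}
M_1=\frac{d-1}{2d}\,S-\frac{\dot q}d\cdotp
\end{equation}

Finally, for $f\in\W^{1,p}(\IR^d)$ we set
$$N(f):=\|f\|_{\L^p}^{1-d/p}\|\nabla f\|_{\L^p}^{d/p}.$$
This quantity is invariant under dilations and bounds the $\dot\B^{d/p}_{p,1}$ norm. Hence
\begin{equation}\label{eq:N}
\|f(\cdot/\ell)\|_{\B^{d/p}_{p,1}(\IR^d)}\leq C_0\bigl(N(f)+\ell^{d/p}\|f\|_{\L^p}\bigr)\qquad(\ell>0).
\end{equation}

\section{Study of the cell problem}\label{s:cell}

Seen at a very small scale near the origin, a smooth solution reduces to its central curve, and inertia is negligible. A perturbation $(A,w)$ of $(q,My)$ at that scale should thus satisfy the \emph{cell problem}
\begin{equation}\label{eq:cell}
\left\{\begin{aligned}
&\partial_tA+(My+w)\cdot\nabla A+\divergence w=0&&\text{in }(0,T)\times\IR^d,\\
&\divergence\IS(q+A,M+Dw)=0&&\text{in }(0,T)\times\IR^d.
\end{aligned}\right.
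\end{equation}
Set $\Sigma:=\partial_\theta\IS(q,M)=2\mu_1M+(\lambda_1\tr M-P_1)\Id$. With coefficients evaluated at $q(t)$, the linearization of \eqref{eq:cell} is
\begin{equation}\label{eq:lin}
\left\{\begin{aligned}
&\partial_t\bar A+My\cdot\nabla\bar A+\divergence\bar w=0,\\
&\mu\Delta\bar w+(\lambda+\mu)\nabla\divergence\bar w+\Sigma\nabla\bar A=0.
\end{aligned}\right.
\end{equation}
We solve both systems in the spaces $X^k$ defined by the norms
$$\|f\|_{X^k}:=\sum_{j\leq k}\|\langle y\rangle^j\nabla^jf\|_{\L^{3/2}\cap\L^r(\IR^d)},\qquad\langle y\rangle:=(1+|y|^2)^{1/2}.$$
An equivalent norm is obtained by applying at most $k$ of the fields $\partial_i$ and $y_j\partial_i$ to $f$. This has two consequences. First, $\|\langle y\rangle^j\nabla^jf\|_{\L^\infty}\lesssim\|f\|_{X^{j+1}}$, so $X^k$ is an algebra for $k\geq1$. Second, Fourier multipliers that are homogeneous of degree $0$ and smooth on the sphere are bounded on $X^k$, since their commutators with those fields are of the same type.

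If $w$ is odd, it has mean zero on each annulus. Poincar\'e's inequality on dyadic annuli then gives
\begin{equation}\label{eq:hardy}
\bigl\||y|^{-1}w\bigr\|_{\L^\beta}\leq C_0\|Dw\|_{\L^\beta}\qquad(\beta=3/2,\,r,\,\infty).
\end{equation}

\begin{proposition}\label{p:cell}
For each $K\geq1$, there are $h_K,C_K>0$ with the following property. Let $(q,M)$ be a curve with $|q|\leq\eps_0$ and $|M|\leq K$. Let $\phi$ be a symmetric Schwartz function with $\|\phi\|_{X^4}\leq K$, and let $0<h\leq h_K$. Then \eqref{eq:cell} has a symmetric solution such that $A(0)=h\phi$ and $(A,Dw)\in\W^{1,\infty}(0,T;X^3)$. Furthermore,
\begin{equation}\label{eq:expansion}
\|(A,Dw)(t)\|_{X^4}\leq C_Kh,\qquad\|(A,Dw)(t)-h(\bar A,D\bar w)(t)\|_{X^3}\leq C_Kh^2
\end{equation}
for all $t\in[0,T]$, where $(\bar A,\bar w)$ solves \eqref{eq:lin} with $\bar A(0)=\phi$.
\end{proposition}

\begin{proof}
Let $\mathcal T_q$ be the multiplier of degree $0$ that maps $\Xi$ to $Dw$, where $\mu\Delta w+(\lambda+\mu)\nabla\divergence w=\divergence\Xi$. The second equation of \eqref{eq:cell} amounts to
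$$Dw=-\mathcal T_q\bigl[\IS(q+A,M+Dw)-\IS(q,M+Dw)\bigr].$$
The right-hand side is affine in $Dw$, and its linear part has norm $O(\|A\|_{X^k})$ on $X^k$. For $k=3,4$ and $A$ small in $X^k$, a Neumann series thus gives $Dw=\mathcal G(q,M,A)$, where $\mathcal G$ is smooth with values in $X^k$ and
\begin{equation}\label{eq:G}
\|\mathcal G(q,M,A)+\mathcal T_q(A\Sigma)\|_{X^k}\leq C_K\|A\|_{X^k}^2.
\end{equation}
If $A$ is symmetric, then so is the primitive $w$ that vanishes at $0$.

The field $V:=My+w$ satisfies $|\nabla^jV|\lesssim(K+\|Dw\|_{X^4})\langle y\rangle^{1-j}$ for $0\leq j\leq4$. Differentiating $\partial_tA+V\cdot\nabla A=f$ and performing weighted $\L^\beta$ estimates, we therefore get, for $k\leq4$,
$$\|A(t)\|_{X^k}\leq\|A(0)\|_{X^k}+C_0\int_0^t\bigl((K+\|Dw\|_{X^4})\|A\|_{X^k}+\|f\|_{X^k}\bigr)\d\tau.$$
We also have $\|w\cdot\nabla A\|_{X^3}\leq C_0\|Dw\|_{X^3}\|A\|_{X^4}$.

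Consider the iteration in which $w$ is computed from the previous value of $A$. By the above two inequalities and Gronwall's lemma, if $h$ is small in terms of $K$, the iterates stay bounded by $C_Kh$ in $\L^\infty(0,T;X^4)$ and converge in $\cC([0,T];X^3)$. The equation bounds $\partial_tA$ in $X^3$, and the smoothness of $\mathcal G$ then bounds $\partial_tDw$.

Finally, $(A-h\bar A,w-h\bar w)$ solves \eqref{eq:lin} up to the term $w\cdot\nabla A$ and the remainder in \eqref{eq:G}. Both are $O(h^2)$ in $X^3$, and Gronwall's lemma gives the second part of \eqref{eq:expansion}.
\end{proof}

\section{The linearized system about a straining flow}\label{s:linear}

Our aim here is to choose $\phi$ so that the solution of \eqref{eq:lin} increases the strain at the origin near time $T$, hardly changes the density there, and is small at time $0$. We fix two absolute constants and a profile:
$$c_*:=\e^{-500},\qquad\eta:=c_*/200,\qquad\Phi(R):=4\e^{-2R}-\e^{-R}.$$

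\begin{definition}
Let $J$ be a positive integer. A curve is \emph{$J$-admissible} if
$$S\geq c_*,\qquad|\dot q|\leq S\qquad\text{and}\qquad|q|\leq1/J\qquad\text{on }[0,T].$$
For such a curve, we put $s(t):=\int_t^TS\,\d\tau$ and $R(t):=Js(t)$.
\end{definition}

By \eqref{eq:M1}, admissible curves satisfy $|M|+|\Sigma|\leq C_0S$.

\begin{proposition}\label{p:packet}
For all large enough $J$, there exist $c_J,C_J>0$ such that the following holds. To each $J$-admissible curve one can associate a symmetric Schwartz function $\phi$, with seminorms bounded in terms of $J$ and $\sup S$, such that the solution of \eqref{eq:lin} with $\bar A(0)=\phi$ satisfies on $[0,T]$
\begin{align}
|\bar S-\Phi(R)S|+|\divergence\bar w(t,0)|&\leq\eta\,\e^{-R/2}S,\label{eq:P1}\\
|\bar A(t,0)|&\leq C_0J^{-2}\min(R,1)\,\e^{-R/2},\label{eq:P2}\\
N(\bar A(t))+S^{-1}N(D\bar w(t))&\leq C_J\,\e^{-c_JR}.\label{eq:P3}
\end{align}
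Here $\bar S(t):=2(\partial_1\bar w_1-\partial_2\bar w_2)(t,0)$.
\end{proposition}

\begin{proof}
In this proof, $o(1)$ refers to $J\to\infty$. It is uniform with respect to $t$ and to the admissible curve, and so are the constants in $O(\cdot)$.

\subsubsection*{First step: plane waves}
Let $F(t):=\exp\int_t^TM\,\d\tau$. For $k=(k_1,k')\in\IR\times\IR^{d-1}$ with $k_1\neq0$, the phase $k\cdot F(t)y$ is transported by the field $My$. Denote by $\hat k$ the unit vector along $F(t)k$, and set
$$z:=|k'|^2/k_1^2,\qquad z_t:=z\,\e^{-s(t)},\qquad n:=\hat k_1^2=\frac1{1+z_t}\cdotp$$
We have $\Sigma=\diag(\Sigma_1,\Sigma_2,\dots,\Sigma_2)$ with $\Sigma_1-\Sigma_2=\mu_1S$. Hence
$$\widehat\Sigma:=\hat k\cdot\Sigma\hat k=\Sigma_2+\mu_1Sn=\Sigma_1-\mu_1S(1-n).$$
If $\bar A=a(t)\e^{ik\cdot F(t)y}$, then the second equation of \eqref{eq:lin} gives
\begin{equation}\label{eq:Dw}
D\bar w=-\bar A\,\Bigl(\frac1\mu\Sigma\hat k-\frac{\lambda+\mu}{\mu\nu}\widehat\Sigma\,\hat k\Bigr)\otimes\hat k.
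\end{equation}
In particular,
\begin{equation}\label{eq:entries}
\divergence\bar w=-\bar A\Bigl(\chi Sn+\frac{\Sigma_2}\nu\Bigr),\qquad
\partial_1\bar w_1=\bar A\Bigl(\frac{\mu_1(\lambda+\mu)}{\mu\nu}Sn^2-\Bigl(\frac{\Sigma_1}\mu-\frac{\lambda+\mu}{\mu\nu}\Sigma_2\Bigr)n\Bigr)\cdotp
\end{equation}
Since $S(1-n)=\frac{\d}{\d t}\log(1+z_t)$, the first equation of \eqref{eq:lin} becomes
$$\frac{\dot a}a=\frac{\widehat\Sigma}\nu=\frac{\Sigma_1}\nu-\chi\,\frac{\d}{\d t}\log(1+z_t).$$
We select the solution $a(t,k):=E(t)H_0(t,z_t)$, where $E(t):=\exp\bigl(-\int_t^T\Sigma_1/\nu\,\d\tau\bigr)$ and, for $i=0,1,2$,
$$H_i(t,z):=(1+z)^{-\chi_0-i}\exp\Bigl(-\int_0^t(\chi-\chi_0)(\tau)\,\partial_\tau\log\bigl(1+z\,\e^{s(t)-s(\tau)}\bigr)\d\tau\Bigr)\cdotp$$
Note that $an^i=E(t)H_i(t,z_t)$.

\subsubsection*{Second step: high order derivatives of $H_i$}
The function $\omega(\tau):=\e^{s(t)-s(\tau)}$ is increasing on $[0,t]$, with values in $(0,1]$. For $|z|<1$, the argument of the last exponential is
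$$\sum_{l\geq1}\gamma_l\frac{(-z)^l}l\qquad\text{with}\quad\gamma_l:=\int_0^t(\chi-\chi_0)\,\d(\omega^l),\qquad|\gamma_l|\leq\eps_1:=C_0/J.$$
Let $c_l(\gamma):=\gamma(\gamma+1)\cdots(\gamma+l-1)/l!$ be the coefficient of $x^l$ in $(1-x)^{-\gamma}$. As a power series in $x=-z$, the exponential minus $1$ is majorized by $(1-x)^{-\eps_1}-1$. Since $\chi_0>0$, the coefficient $H_{i,l}$ of $(-z)^l$ in $H_i$ thus satisfies
$$|H_{i,l}-c_l(\chi_0+i)|\leq c_l(\chi_0+i+\eps_1)-c_l(\chi_0+i).$$
For $l\in\{J,2J\}$, we have
$$\frac{c_l(\chi_0+i+\eps_1)}{c_l(\chi_0+i)}=\prod_{j=0}^{l-1}\Bigl(1+\frac{\eps_1}{\chi_0+i+j}\Bigr)=1+O\Bigl(\frac{\log J}J\Bigr)\cdotp$$
Moreover, $c_l(\chi_0+i)=\varkappa_i\,l^i\,c_l(\chi_0)(1+o(1))$, with
$$\varkappa_0=1,\qquad\varkappa_1=\frac1{\chi_0},\qquad\varkappa_2=\frac1{\chi_0(\chi_0+1)}\cdotp$$
The functions $H_i(t,\cdot)$ are holomorphic and uniformly bounded on $|z|\leq1/2$. By Cauchy's estimates, there is $z_J\in(0,1/4)$, independent of $t$ and of the curve, such that
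\begin{equation}\label{eq:taylor}
\frac{(-1)^l\,\partial_z^lH_i(t,z)}{l!\,c_l(\chi_0)}=\varkappa_i\,l^i(1+o(1))\qquad\text{for }0\leq z\leq z_J\text{ and }l\in\{J,2J\}.
\end{equation}

\subsubsection*{Third step: choice of the packet}
Fix a nonnegative $\varphi\in\cC_c^\infty((0,z_J))$ with integral $1$, and put $W_l:=\varphi^{(l)}/(l!\,c_l(\chi_0))$. Since $|\Sigma_1|\leq C_0S$, we have $E=\e^{O(R/J)}$. Integrating by parts $l$ times and using \eqref{eq:taylor}, we find for $l\in\{J,2J\}$
$$I_i^l(t):=E(t)\int W_l(z)H_i(t,z\e^{-s(t)})\,\d z=\varkappa_i\,l^i\bigl(\e^{-lR/J}+o(1)\e^{-R/2}\bigr).$$
Introduce the function of $\theta$
$$\kappa:=\frac{2d}{d-1}\,\frac{\mu_1(\lambda+\mu)}{\mu\nu}\cdotp$$
Assumption \eqref{eq:hyp} ensures that $\kappa(0)\neq0$. We may thus set
$$W:=\frac{W_{2J}-\vartheta W_J}{\kappa(0)\varkappa_2J^2}\qquad\text{with}\quad\vartheta:=\frac{I_0^{2J}(T)}{I_0^J(T)}=1+o(1).$$
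Let $I_i$ be defined like $I_i^l$, with $W$ in place of $W_l$. Then $I_0(T)=0$ and
\begin{equation}\label{eq:moments}
|I_0|\leq C_0J^{-2}\e^{-R/2},\qquad|I_1|\leq C_0J^{-1}\e^{-R/2},\qquad\kappa(q)I_2=\Phi(R)+o(1)\e^{-R/2}.
\end{equation}

Next, let $\mathsf W(k):=\psi(k_1)z^{(3-d)/2}W(z)$, where $\psi$ is smooth, even and supported in $1<|k_1|<2$. In polar coordinates for $k'$, one sees that $\psi$ can be normalized so that $\int f(z)\mathsf W(k)\,\d k=\int f(z)W(z)\,\d z$ for all $f$. The function $\mathsf W$ is symmetric and belongs to $\cC^\infty_c(\IR^d)$. We define
$$\bar A(t,y):=\int a(t,k)\,\e^{ik\cdot F(t)y}\,\mathsf W(k)\,\d k,\qquad\phi:=\bar A(0).$$
This function is real and symmetric. Together with the superposition of \eqref{eq:Dw}, it solves \eqref{eq:lin}.

By symmetry, $\bar S=\frac2{d-1}(d\,\partial_1\bar w_1-\divergence\bar w)(t,0)$. Hence \eqref{eq:entries} yields
$$\bar A(t,0)=I_0,\qquad\divergence\bar w(t,0)=O\bigl(S(|I_0|+|I_1|)\bigr),\qquad\bar S=\kappa(q)SI_2+O\bigl(S(|I_0|+|I_1|)\bigr).$$
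Now \eqref{eq:P1} follows from \eqref{eq:moments} if $J$ is large. Furthermore, $\dot I_0=-\divergence\bar w(t,0)=O(S/J)$ and $I_0(T)=0$, whence $|I_0|\leq C_0s/J=C_0R/J^2$. Combined with \eqref{eq:moments}, this gives \eqref{eq:P2}.

\subsubsection*{Last step: size of the packet}
The vector $\hat k$ is proportional to $(k_1,\e^{-s/2}k')$. On the support of $\mathsf W$, it is thus a smooth function of $k$, uniformly in $s\geq0$. The same is true of $H_0(t,z_t)$. Therefore
$$\bar A(t,y)=E(t)\Psi_t(F(t)y)\qquad\text{and}\qquad D\bar w(t,y)=S(t)E(t)\widetilde\Psi_t(F(t)y),$$
where $\Psi_t$ and $\widetilde\Psi_t$ lie in a bounded subset of the Schwartz space that depends only on $J$. This proves the claim on the seminorms of $\phi$.

For any $\Psi$, we have $N(\Psi(F\,\cdot))\leq(\det F)^{-1/p}|F|^{d/p}N(\Psi)$. Here $\det F(t)=\e^{q(t)-q(T)}$. Since $M_1\geq M_2$, \eqref{eq:M1} gives $|F|\leq C_0\e^{\frac{d-1}{2d}s}$. On the other hand,
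$$\frac{\Sigma_1}\nu=\frac{d-1}{2d}\,2\chi S-\Bigl(\frac{2\chi}d+\frac{\lambda_1}\nu\Bigr)\dot q-\frac{P_1}\nu\cdotp$$
The middle term is the time derivative of a bounded function of $q$, and the last one is bounded. So the left-hand side of \eqref{eq:P3} is at most
$$C_J\exp\Bigl(-\frac{d-1}{2d}\Bigl(2\chi_0-\frac dp-\frac{C_0}J\Bigr)s\Bigr)\cdotp$$
As $2\chi_0>d/p$, this gives \eqref{eq:P3} for large $J$.
\end{proof}

\section{Insertion of a layer in the compressible Navier--Stokes system}\label{s:insertion}

We now show that the cell problem describes the effect of a sufficiently small-scale perturbation on a smooth solution. Fix a radial $\zeta\in\cC_c^\infty(\Omega)$, with $0\leq\zeta\leq1$, that equals $1$ near the origin. For $0<\ell\leq1$, set
$$A^\ell(t,x):=A(t,x/\ell),\qquad w^\ell(t,x):=\ell\,w(t,x/\ell).$$

\begin{proposition}\label{p:insertion}
Let $(\theta^0,u^0)$ be a smooth symmetric solution of \eqref{eq:theta} on $[0,T]$, with data in $\cC_c^\infty(\Omega)$ and $|\theta^0|\leq\eps_0$. Let $(A,w)$ be given by Proposition~\ref{p:cell} for its central curve, and assume that $\|A(t)\|_{\L^\infty}+\|A(t)\|_{X^1}\leq\eps_0$ on $[0,T]$. Define
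$$\theta^a:=\theta^0+\zeta A^\ell,\qquad u^a:=u^0+\zeta w^\ell.$$
For small $\ell$, there is a number $c_\ell=O(\ell^d)$ such that the solution $(\theta,u)$ with data $(\theta^a(0)+c_\ell\zeta,u^a(0))\in\cC_c^\infty(\Omega)$ has the same mass as $(\theta^0,u^0)$, is smooth on $[0,T]\times\overline\Omega$, and satisfies
\begin{equation}\label{eq:error}
\|\theta-\theta^a\|_{\L^\infty(0,T;\W^{1,r})}+\|u-u^a\|_{\W^{2,1}_r(T)}\leq C\ell^{d/r}.
\end{equation}
The constant $C$ may depend on $(\theta^0,u^0,A,w)$, but not on $\ell$.
\end{proposition}

\begin{proof}
The field $w(0)$ is smooth by elliptic regularity. Since $A(0)$ is a Schwartz function, adding $\zeta A^\ell(0)$ to $\theta^0(0)$ changes the mass by $O(\ell^d)$. This is compensated by a suitable $c_\ell=O(\ell^d)$.

We use the norms
$$\|f\|_Y:=\sum_{\beta\in\{3/2,r\}}\ell^{1-d/\beta}\|f\|_{\L^\beta(\Omega)},\qquad\|f\|_{Y^j}:=\sum_{i\leq j}\|\nabla^if\|_Y.$$
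Uniformly in $\ell$, they satisfy
\begin{equation}\label{eq:Y}
\|f(\cdot/\ell)\|_Y\leq C_0\ell\|f\|_{X^0}\qquad\text{and}\qquad\|f\|_{\L^\infty}\leq C_0\|f\|_{Y^1}.
\end{equation}
For the second inequality, extend $f$ to $\IR^d$, bound $|f(x)|$ by $C_0\int|\nabla f(x')||x-x'|^{1-d}\d x'$, split the integral at $|x-x'|=\ell$, and use that $3/2<d<r$.

\subsubsection*{First step: the residuals}
By Proposition~\ref{p:cell} and \eqref{eq:hardy}, the function
$$g:=\sum_{j\leq2}\bigl(\langle y\rangle^j|\nabla^jA|+\langle y\rangle^{j-1}|\nabla^jw|\bigr)+\langle y\rangle^{-1}|\partial_tw|$$
is bounded in $\L^{3/2}\cap\L^\infty(\IR^d)$, uniformly in time. With $g^\ell:=g(t,\cdot/\ell)$, we have on $\Omega$
\begin{equation}\label{eq:g}
\sum_{j\leq2}\bigl((\ell+|x|)^j|\nabla^jA^\ell|+(\ell+|x|)^{j-1}|\nabla^jw^\ell|\bigr)+|\partial_tw^\ell|\leq Cg^\ell\leq C.
\end{equation}
Let $f_1$ and $f_2$ be the errors made by $(\theta^a,u^a)$ in the two equations of \eqref{eq:theta}. We claim that
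\begin{equation}\label{eq:residual}
|f_1|+|\nabla f_1|+|f_2|\leq Cg^\ell,\qquad\text{whence}\qquad\|f_1\|_{Y^1}+\|f_2\|_Y\leq C\ell.
\end{equation}
Indeed, the first equation of \eqref{eq:cell} gives
$$f_1=\zeta\bigl(u^0-Mx+(\zeta-1)w^\ell\bigr)\cdot\nabla A^\ell+\zeta w^\ell\cdot\nabla\theta^0+(A^\ell u^a+w^\ell)\cdot\nabla\zeta.$$
Since $u^0-Mx=O(|x|^2)$ and $Du^0-M=O(|x|)$, the bound on $f_1$ and $\nabla f_1$ follows from \eqref{eq:g}.

As for $f_2$, \eqref{eq:g} shows that the perturbation changes the inertial terms by $O(g^\ell)$. The same holds for all the terms on the set where $\zeta\neq1$, which is away from the origin. Near the origin, set $V^0:=(\theta^0,Du^0)$ and $V^\ell:=(A^\ell,Dw^\ell)$. Then
$$\divergence\IS(V^0+V^\ell)=\IS'(V^0+V^\ell)\nabla V^0+\IS'(V^0+V^\ell)\nabla V^\ell.$$
The first term equals $\divergence\IS(V^0)+O(g^\ell)$. In the second one, replacing $V^0(t,x)$ by $V^0(t,0)=(q,M)$ costs $O(|x||\nabla V^\ell|)=O(g^\ell)$, and what remains vanishes by \eqref{eq:cell}. This proves \eqref{eq:residual}.

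\subsubsection*{Second step: stability}
The differences $b:=\theta-\theta^a$ and $v:=u-u^a$ satisfy $b(0)=c_\ell\zeta$, $v(0)=0$, $v|_{\partial\Omega}=0$ and
$$\partial_tb+u\cdot\nabla b=-\divergence v-v\cdot\nabla\theta^a-f_1,\qquad\partial_tv+L_0v=f,$$
with
\begin{multline*}
f:=(L_0-L_\theta)v+(L_{\theta^a}-L_\theta)u^a+B(\theta,Du)\nabla\theta-B(\theta^a,Du^a)\nabla\theta^a\\
-u\cdot\nabla v-v\cdot\nabla u^a-f_2.
\end{multline*}
We argue on an interval $[0,T']\subset[0,T]$ on which the solution exists, $|b|\leq\eps_0$ and $|\nabla v|\leq1$. There we have $|\theta|\leq3\eps_0$ and $|\nabla u|\leq C$.

Let $G:=\ell^{-1}g^\ell$. Then $\|G\|_Y\leq C$ and
$$|\nabla(\zeta A^\ell)|+|x||\nabla^2(\zeta A^\ell)|+|\nabla^2(\zeta w^\ell)|\leq CG.$$
Since $v$ is odd and vanishes on $\partial\Omega$, we have $|v|\leq|x|\|\nabla v\|_{\L^\infty}$. By \eqref{eq:Y},
$$\|v\cdot\nabla\theta^a\|_{Y^1}\leq C\|v\|_{Y^1}+C\|\nabla v\|_{\L^\infty}\|G\|_Y\leq C\|v\|_{Y^2}.$$
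As $\|b(0)\|_{Y^1}\leq C\ell$, the $\W^{1,\beta}$ estimates for the transport equation and \eqref{eq:residual} give
\begin{equation}\label{eq:b}
\|b(t)\|_{Y^1}\leq C\ell+C\int_0^t\|v\|_{Y^2}\,\d\tau.
\end{equation}

Next, $B$ is affine in $Du$, with a linear part bounded by $C_0$. Hence
$$|f|\leq C_0\eps_0|\nabla^2v|+C_0|\nabla v||\nabla(\zeta A^\ell)|+C\bigl(|b|G+|b|+|\nabla b|+|v|+|\nabla v|\bigr)+|f_2|.$$
We have $\|\nabla(\zeta A^\ell)\|_Y\leq C_0\|A\|_{X^1}\leq C_0\eps_0$. Using \eqref{eq:Y}, \eqref{eq:residual} and the interpolation inequality $\|v\|_{Y^1}\leq\epsilon\|v\|_{Y^2}+C_\epsilon\|v\|_Y$, we obtain
$$\|f\|_Y\leq C_0\eps_0\|v\|_{Y^2}+C\bigl(\|b\|_{Y^1}+\|v\|_Y+\ell\bigr).$$
Let $Z(t):=\int_0^t(\|\partial_\tau v\|_Y+\|v\|_{Y^2})^r\d\tau$. By \eqref{eq:b} and $v(0)=0$,
$$\|b(t)\|_{Y^1}^r+\|v(t)\|_Y^r\leq C(\ell^r+Z(t)).$$
We apply \eqref{eq:maxreg} for both values of $\beta$. If $\eps_0$ has been chosen small in terms of $C_0$, the first term in the bound for $f$ is absorbed, and we get
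$$Z(t)\leq C\ell^r+C\int_0^tZ\,\d\tau.$$
Gronwall's lemma yields $Z^{1/r}+\|b\|_{Y^1}\leq C\ell$. Keeping only $\beta=r$, we obtain \eqref{eq:error} on $[0,T']$.

For small $\ell$, \eqref{eq:embed} now gives $|b|\leq\eps_0/2$ and $|\nabla v|\leq1/2$. A continuity argument and Proposition~\ref{p:classical} complete the proof.
\end{proof}

Let us record the consequences that we need. Below, $o_\ell(1)$ denotes a quantity that tends to $0$ with $\ell$, uniformly on $[0,T]$, everything else being fixed. By \eqref{eq:error} and \eqref{eq:embed}, the central curve of $(\theta,u)$ is
\begin{equation}\label{eq:newcurve}
\bigl(q+A(t,0)+o_\ell(1),\ M+Dw(t,0)+o_\ell(1)\bigr).
\end{equation}
Inequality \eqref{eq:g} gives $\|w^\ell\|_{\W^{1,r}(\Omega)}\leq C\ell^{d/r}$, whence
\begin{equation}\label{eq:newu}
\|u-u^0\|_{\W^{1,r}}=o_\ell(1).
\end{equation}
Since $N(f)\leq C_0\|f\|_{X^1}$, we deduce from \eqref{eq:N} and \eqref{eq:expansion} that
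\begin{equation}\label{eq:newB}
\|\theta-\theta^0\|_{\B^{d/p}_{p,1}}+\|u-u^0\|_{\B^{d/p+1}_{p,1}}\leq C_0h\bigl(N(\bar A)+N(D\bar w)\bigr)+C_Kh^2+o_\ell(1).
\end{equation}
Finally, $A(t,y)\to0$ as $|y|\to\infty$, uniformly in $t$. Considering separately $|x|\leq\sqrt\ell$ and $|x|>\sqrt\ell$, we get
\begin{equation}\label{eq:newsup}
\sup|\theta|\leq\max\bigl(\sup|\theta^0|,\ \sup|q|+\sup|A|\bigr)+o_\ell(1).
\end{equation}

\section{Blow-up for the compressible Navier--Stokes system}\label{s:blowup}

\begin{proof}[Proof of Theorems~\ref{Thm:main} and~\ref{Thm:smooth}]
We may assume that $m\leq2$. We fix $J$ large enough for Proposition~\ref{p:packet} to apply, and large in terms of $C_0$, $\eps_0$ and $\eps$. We then fix $\delta>0$ such that $\delta\leq\min(\eta c_*,J^{-2})$ and $\delta$ is small in terms of $\eps$ and $m$.

We construct a sequence $(\theta^n,u^n)$ of smooth symmetric solutions on a fixed interval $[0,T]$. The objects attached to the $n$-th central curve are denoted by $q_n$, $S_n$ and $R_n$.

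\subsubsection*{First step: initialization and choice of the amplitudes}
Let $U(x):=\frac3{4d}\zeta(x)\bigl((d-1)x_1,-x'\bigr)$, and let $(\theta^0,u^0)$ be the solution with data $(0,\varrho\,U(\cdot/\varrho))$. We take $\varrho$ so small that $\|u^0(0)\|_{\W^{1,r}}\leq\eps/4$. At time $0$, we have $S_0=3/2$ and $\dot q_0=0$. Hence there is $T\leq\min(\eps,1/(2J))$ such that on $[0,T]$
\begin{equation}\label{eq:init}
1\leq S_0\leq2,\qquad|\dot q_0|\leq c_*/2,\qquad|\theta^0|\leq J^{-2},\qquad\|u^0\|_{\W^{1,r}}\leq\eps/2.
\end{equation}
In particular, $R_0\leq1$.

The amplitudes $h_n\in(0,1/100]$ are chosen in advance. Put $\sigma_n:=\sum_{j<n}h_j$. For $J$-admissible curves with $S\leq2\e^{4\sigma_n}$ and the packets of Proposition~\ref{p:packet}, all the constants $C_K$ and $1/h_K$, as well as any fixed seminorms of $\phi$, are bounded by a locally bounded function of $\sigma_n$. We may therefore take $h_n$ constant and small enough while $\sigma_n$ stays between two consecutive integers, in such a way that
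\begin{itemize}
\item $\sigma_n\to\infty$;
\item $h_n\leq h_K$ and $\|A\|_{\L^\infty}+\|A\|_{X^1}\leq\min(\eps_0,1/J)$ at step $n$;
\item the terms $C_Kh_n^2$ and $C_Kh_n^m$ met at step $n$ are at most $e_n/2$, where $e_n:=\delta h_n\e^{-\sigma_n}$.
\end{itemize}
The last requirement can be met because $m>1$. Observe that
\begin{equation}\label{eq:sume}
\sum_nh_n\e^{-\sigma_n}\leq2\qquad\text{and}\qquad\sum_ne_n\leq2\delta.
\end{equation}

\subsubsection*{Second step: the recursion}
Assume that, for all $j\leq n$,
\begin{equation}\label{eq:induction}
\text{the $j$-th curve is $J$-admissible},\quad S_j\leq2\e^{4\sigma_j},\quad R_j\leq1+4\sigma_j,\quad|\theta^j|\leq3/J.
\end{equation}
This holds for $n=0$ by \eqref{eq:init}. Let $\phi_n$ be the packet associated with the $n$-th curve. We define $(\theta^{n+1},u^{n+1})$ by Proposition~\ref{p:insertion}, with $A(0)=h_n\phi_n$. The scale $\ell=\ell_n$ is chosen last, so small that all the terms $o_\ell(1)$ are at most $e_n/2$.

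Recall that $\dot q=-\tr M$, and note that $e_n\leq\eta h_n\e^{-\sigma_n}S_n$. Combining \eqref{eq:newcurve}--\eqref{eq:newsup} with \eqref{eq:expansion} and \eqref{eq:P1}--\eqref{eq:P3}, we get on $[0,T]$
\begin{align}
S_{n+1}=(1+h_n\Phi_n)S_n\quad\text{with}\quad|\Phi_n-\Phi(R_n)|&\leq\eta\bigl(\e^{-R_n/2}+\e^{-\sigma_n}\bigr),\label{eq:R1}\\
|\dot q_{n+1}-\dot q_n|&\leq\eta h_n\bigl(\e^{-R_n/2}+\e^{-\sigma_n}\bigr)S_n,\label{eq:R2}\\
|q_{n+1}-q_n|&\leq C_0J^{-2}h_n\min(R_n,1)\e^{-R_n/2}+e_n,\label{eq:R3}
\end{align}
as well as
\begin{gather}
\|\theta^{n+1}-\theta^n\|_{\B^{d/p}_{p,1}}+\|u^{n+1}-u^n\|_{\B^{d/p+1}_{p,1}}\leq C_Jh_n(1+S_n)\e^{-c_JR_n}+e_n,\label{eq:R4}\\
\|u^{n+1}-u^n\|_{\W^{1,r}}\leq e_n,\qquad\sup|\theta^{n+1}|\leq\max\bigl(\sup|\theta^n|,2/J\bigr)+e_n.\label{eq:R5}
\end{gather}

Consider now the increment $f_\ell:=\zeta\,(h_n\phi_n(\cdot/\ell)+c_\ell)$ of the initial data. For small $\ell$, it is bounded by $C_Kh_n$ in $\B^{d/p}_{p,m}(\IR^d)$ and in $\H^{d/2}(\IR^d)$. As $\ell\to0$, each of its dyadic blocks tends to $0$, and $f_\ell\to0$ in $\cC^\infty$ away from the origin. Taking $\ell_n$ smaller if necessary, we thus also have
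\begin{equation}\label{eq:R6}
\|\theta^{n+1}(0)\|^m_{\B^{d/p}_{p,m}}\leq\|\theta^n(0)\|^m_{\B^{d/p}_{p,m}}+e_n,\qquad
\|\theta^{n+1}(0)\|^2_{\H^{d/2}}\leq\|\theta^n(0)\|^2_{\H^{d/2}}+e_n,
\end{equation}
and $f_{\ell_n}$ has norm at most $2^{-n}$ in $\cC^n(\{|x|\geq2^{-n}\})$.

\subsubsection*{Third step: closing the induction}
We prove \eqref{eq:induction} for $j=n+1$. Fix $t\in[0,T]$. Since $|\Phi(R)|\leq3\e^{-R}$, we have
\begin{equation}\label{eq:Phin}
|\Phi_j|\leq\min\bigl(4,\ 4\e^{-R_j/2}+\eta\e^{-\sigma_j}\bigr)\qquad(j\leq n).
\end{equation}
In particular, $0<S_{n+1}\leq2\e^{4\sigma_{n+1}}$.

Multiply \eqref{eq:R1} by $J$ and integrate over $[t,T]$. As $\d R_j=-JS_j\,\d t$, we find
$$R_{j+1}-R_j=h_j\Bigl(\int_0^{R_j}\Phi(R)\,\d R+\mathcal E_j\Bigr),\qquad
|\mathcal E_j|\leq\eta\bigl(\min(R_j,2)+\e^{-\sigma_j}R_j\bigr).$$
The integral equals $(1-\e^{-R_j})(1+2\e^{-R_j})$. Moreover, $R_j\leq1+4\sigma_j$ and $(1+4\sigma)\e^{-\sigma}\leq2$, so that $|\mathcal E_j|\leq4\eta\min(R_j,1)$. Consequently,
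\begin{equation}\label{eq:growth}
\tfrac12h_j\min(R_j,1)\leq R_{j+1}-R_j\leq4h_j\min(R_j,1)\qquad(j\leq n).
\end{equation}
This gives $R_{n+1}\leq1+4\sigma_{n+1}$, and also
\begin{equation}\label{eq:sum}
\sum_{j\leq n}h_j\min(R_j,1)\e^{-R_j/2}\leq2\sum_{j\leq n}(R_{j+1}-R_j)\e^{-R_j/2}\leq2\e^{1/50}\int_0^\infty\e^{-R/2}\d R\leq5.
\end{equation}

By \eqref{eq:growth}, the sequence $R_j(t)$ is nondecreasing. Call the index $j$ \emph{early} if $R_j(t)\leq1/10$, and \emph{late} otherwise. For early indices, $\Phi_j\geq\Phi(1/10)-2\eta\geq2$, so that
\begin{equation}\label{eq:early}
S_{j+1}-S_j\geq2h_jS_j.
\end{equation}
For late indices, \eqref{eq:sum}, \eqref{eq:Phin} and \eqref{eq:sume} give
$$\sum_{j\text{ late}}h_j\e^{-R_j/2}\leq50\qquad\text{and}\qquad\sum_{j\text{ late}}|\log(1+h_j\Phi_j)|\leq2\sum_{j\text{ late}}h_j|\Phi_j|\leq402.$$
Thus the strain increases along the early steps, and can afterwards only drop by a factor $\e^{-402}$. Therefore
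\begin{equation}\label{eq:lower}
S_{n+1}\geq c_*S_j\qquad\text{for all }j\leq n+1.
\end{equation}
In particular, $S_{n+1}\geq c_*$.

Next, we sum \eqref{eq:R2} over $j\leq n$. By \eqref{eq:early} and \eqref{eq:lower}, the early indices contribute at most $\eta\sum_{j\text{ early}}(S_{j+1}-S_j)\leq\eta S_{n+1}/c_*$. The late ones contribute at most $52\eta S_{n+1}/c_*$. Hence
$$|\dot q_{n+1}|\leq\frac{c_*}2+\frac{53}{200}S_{n+1}\leq S_{n+1}.$$
Finally, \eqref{eq:R3}, \eqref{eq:sum} and \eqref{eq:R5} yield, for $J$ large,
$$|q_{n+1}|\leq(1+5C_0)J^{-2}+2\delta\leq1/J\qquad\text{and}\qquad|\theta^{n+1}|\leq2/J+2\delta\leq3/J.$$
This completes the induction.

\subsubsection*{Last step: passing to the limit}
Let $T'<T$. Then $R_0(T')>0$. By \eqref{eq:growth} and $\sigma_n\to\infty$, the sequence $R_n(T')$ reaches $1$ after finitely many steps, and then increases by at least $h_n/2$ at each step. So there is $C_{T'}$ such that
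\begin{equation}\label{eq:linear}
R_n(t)\geq R_n(T')\geq\tfrac12\sigma_n-C_{T'}\qquad\text{for all }t\in[0,T']\text{ and all }n.
\end{equation}
By \eqref{eq:Phin}, the sums $\sum_nh_n|\Phi_n|$ are bounded on $[0,T']$. Hence the $S_n$ are bounded on $[0,T']$, uniformly in $n$. The right-hand side of \eqref{eq:R4} is then summable, uniformly on $[0,T']$.

It follows that $(\theta^n,u^n)$ converges to some $(\theta,u)$ in $\cC([0,T'];\B^{d/p}_{p,1}\times\B^{d/p+1}_{p,1})$ for every $T'<T$. In particular, $\theta^n$, $u^n$ and $Du^n$ converge uniformly on $[0,T']\times\overline\Omega$. Thus $(\rho,u):=(\e^\theta,u)$ solves \eqref{eq:CNS} and has the stated regularity.

Property (2) follows from $|\theta^n|\leq3/J$ and $\|u^n\|_{\W^{1,r}}\leq\eps/2+2\delta$. All the densities have the same mass as $\e^{\theta^0(0)}=1$. By \eqref{eq:R6} and the line that follows it, $\theta(0)$ is smooth away from the origin and
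$$\|\theta(0)\|^m_{\B^{d/p}_{p,m}}\leq2\delta,\qquad\|\theta(0)\|^2_{\H^{d/2}}\leq2\delta.$$
In both spaces, $\|\e^f-1\|\lesssim\|f\|$ whenever $|f|\leq1$. This gives (1) for $\delta$ small. The same arguments apply to each $(\rho^n,u^n):=(\e^{\theta^n},u^n)$.

Let $S$ be the strain of the limit at the origin. By \eqref{eq:lower}, we have $S\geq c_*S_n$ on $[0,T)$ for every $n$. Using \eqref{eq:linear},
$$4\int_0^T|Du(t,0)|\,\d t\geq\int_0^TS\,\d t\geq c_*\int_0^TS_n\,\d t=\frac{c_*}JR_n(0)\longrightarrow\infty.$$
This proves (3), as well as Theorem~\ref{Thm:smooth}. Uniqueness is proved in the Appendix.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:critical}]
For $d<p<2d$, the product is continuous from $\B^{d/p}_{p,1}\times\B^{s}_{p,1}$ to $\B^s_{p,1}$ when $s\in\{d/p-1,d/p\}$, and smooth functions act on $\B^{d/p}_{p,1}$ (see \cite[Sec.~5]{DT}). By the equations, the solution of Theorem~\ref{Thm:main} therefore satisfies
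$$\partial_tu\in\cC([0,T);\B^{d/p-1}_{p,1})\qquad\text{and}\qquad\partial_t\rho+u\cdot\nabla\rho\in\cC([0,T);\B^{d/p}_{p,1}).$$
On each $[0,T']$ with $T'<T$, it thus belongs to the class in which uniqueness is proved in \cite{DT}, by means of Lagrangian coordinates. So it is the solution of \cite[Thm.~1.1]{DT}. That class imposes $\nabla u\in\L^1_t(\L^\infty)$, so by (3) the lifespan is exactly $T$. Finally, $\W^{1,r}\hookrightarrow\L^\infty\cap\B^{d/p-1}_{p,1}$, and the bounds follow after decreasing $\eps$.
\end{proof}

\appendix
\section{Results on smoothness and uniqueness}

Let $X$ be the flow of $u$ and $\bar u:=u\circ X$, so that $DX=\Id+\int_0^tD\bar u\,\d\tau$. Then $\rho\circ X=\rho_0/\det DX$, and \eqref{eq:CNS} reduces to
\begin{equation}\label{eq:lagrange}
\rho_0\partial_t\bar u=\divergence\mathcal S(\rho_0,DX,D\bar u),\qquad
\mathcal S(\rho_0,F,G):=\IS\Bigl(\log\frac{\rho_0}{\det F},GF^{-1}\Bigr)\operatorname{cof}F.
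\end{equation}
The function $\mathcal S$ is smooth, and affine in $G$. For $v\in\H^1_0$, we have
$$\int\bigl(\mu(0)(Dv+{}^T\!Dv)+\lambda(0)\divergence v\Id\bigr):Dv\,\d x\geq\min(\mu(0),\nu(0))\|Dv\|_{\L^2}^2.$$
By perturbation and a change of variables, the form $\int\partial_G\mathcal S\,Dv:Dv$ is thus coercive on $\H^1_0$ along any Lipschitz flow for which $|\theta|\leq3\eps_0$.

\begin{proof}[Proof of Proposition~\ref{p:classical}]
Local existence and uniqueness for data in $\W^{1,r}\times\W^{2-2/r,r}$, with a positive density and a velocity vanishing on $\partial\Omega$, follow from maximal regularity and a contraction argument for \eqref{eq:lagrange} (see \cite{Sol,Kot}). The existence time is bounded from below in terms of the norm of $(\theta_0,u_0)$. This gives the continuation criterion.

For smoothness, we first differentiate \eqref{eq:lagrange} $j$ times with respect to $t$. This gives a linear parabolic system for $\partial_t^j\bar u$, with leading coefficients $\partial_G\mathcal S\in\cC([0,T];\W^{1,r})$ and data in $\cC_c^\infty(\Omega)$. Its source term is the divergence of a smooth function of $\rho_0$, $DX$ and the $D\partial_t^i\bar u$ with $i<j$. By induction, this term is in $\L^r((0,T)\times\Omega)$, and the linear system has a solution in $\W^{2,1}_r(T)$ by \cite{DHP}. Integrating in time and using coercivity identifies that solution with $\partial_t^j\bar u$. Hence $X\in\cC^\infty([0,T];\W^{2,r})$.

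Next, let $\mathcal V(X,f)$ be the solution $v$ of $\divergence\mathcal S(\rho_0,DX,Dv)=f$ that vanishes on $\partial\Omega$. By coercivity and elliptic regularity, $\mathcal V$ is smooth from $\W^{k+1,r}\times\W^{k-1,r}$ to $\W^{k+1,r}$ for each $k\geq1$, when $X$ is close to the flow in $\cC^1$. If $k\geq2$, it grows at most linearly with $\|X\|_{\W^{k+1,r}}$ when $(X,f)$ is bounded in $\W^{k,r}\times\W^{k-1,r}$. The flow solves the ordinary differential equation $\partial_tX=\mathcal V(X,\rho_0\partial_t\bar u)$ with smooth initial value. So $X\in\cC^\infty([0,T];\W^{k,r})$ implies $X\in\cC^\infty([0,T];\W^{k+1,r})$, by the Cauchy--Lipschitz theorem and Gronwall's lemma. We conclude by induction on $k$.
\end{proof}

\begin{proof}[Proof of the uniqueness statement in Theorem~\ref{Thm:main}]
Let $(\rho_1,u_1)$ be the solution constructed in Section~\ref{s:blowup}, and let $(\rho_2,u_2)$ be another one in the stated class. Both flows are $\cC^1$ diffeomorphisms, so \eqref{eq:lagrange} holds for both in the weak sense. Set $v:=\bar u_1-\bar u_2$. Since $D\bar u_2$ is bounded,
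$$\mathcal S(\rho_0,DX_1,D\bar u_1)-\mathcal S(\rho_0,DX_2,D\bar u_2)=\partial_G\mathcal S(\rho_0,DX_1)\,Dv+O\Bigl(\int_0^t|Dv|\,\d\tau\Bigr)\cdotp$$
We have $v\in\L^2(0,T';\H^1_0)$ and $\rho_0\partial_tv\in\L^2(0,T';\H^{-1})$, so we may test the equation for the difference with $v$. By coercivity,
$$\frac12\|\sqrt{\rho_0}\,v(t)\|_{\L^2}^2+c\int_0^t\|Dv\|_{\L^2}^2\,\d\tau\leq Ct\int_0^t\|Dv\|_{\L^2}^2\,\d\tau.$$
Hence $v=0$ for $t<c/C$. Repeating the argument on successive intervals of the same length gives $v=0$ on $[0,T']$, and the two solutions coincide.
\end{proof}

\end{document}
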